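\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ehz}{c_{_{\rm EHZ}}}
\newcommand{\cG}{c_{_{\rm G}}}
\newcommand{\cZ}{c_{_{\rm Z}}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{On the Gromov width of convex bodies\\ without central symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound the Gromov width of a convex body in $\R^{2n}$ from below by its Ekeland--Hofer--Zehnder capacity, with a factor that depends only on the asymmetry of one Lagrangian projection of the body. Consequently, the two capacities agree up to a universal constant for all time-reversible convex bodies. With no symmetry assumption, they agree up to a constant depending only on $v$ for all convex bodies that fill a fraction $v^{-2n}$ of a ball.
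\end{abstract}

\section{Introduction and main results}

The Ekeland--Hofer--Zehnder (EHZ) capacity of a convex body $K\subset\R^{2n}$ is the least action of a closed characteristic on $\partial K$. For polytopes, Haim-Kislev \cite{HK} expressed it as the solution of a finite-dimensional optimization problem. Much less is known about the Gromov width $\cG(K)$, the supremum of $\pi r^2$ over the balls of radius $r$ that embed symplectically in $K$. One always has
\[ \cG(K)\le \ehz(K)\le \cZ(K), \]
where $\cZ$ is the cylindrical capacity. The three numbers were long expected to coincide, until Haim-Kislev and Ostrover \cite{HKO} used the formula of \cite{HK} to find a polytope with $\cG<\ehz$. The following weaker form of the conjecture survives their example (see \cite{Ostrover,GO}).

\begin{conjecture}\label{conj}
There is a universal constant $C$ such that $\cZ(K)\le C\,\cG(K)$ for every $n$ and every convex body $K\subset\R^{2n}$.
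\end{conjecture}

John's theorem gives the factor $4n^2$ in general and $2n$ for centrally symmetric bodies (cf.\ \cite{Viterbo}). Gluskin and Ostrover \cite{GO} proved that $\cZ$ and $\ehz$ agree up to a universal constant on centrally symmetric bodies. This paper is about the other half of the conjecture, the comparison of $\ehz$ with $\cG$. Here one has to produce a large embedded ball, knowing only that there are no short closed characteristics. The closest earlier result is the recent theorem of OpenAI \cite{OpenAI} that $\cG(F\times F^\circ)=4$ for every centrally symmetric convex body $F\subset\R^n$. Both the product structure and the symmetry of $F$ enter its proof. Our goal is to find large balls in bodies that have neither.

The \emph{asymmetry} of a convex body $T$ is the least $s\ge1$ such that $-(T-p)\subset s(T-p)$ for some point $p$. It equals $1$ exactly when $T$ has a center of symmetry. A \emph{Lagrangian shadow} of $K\subset\R^{2n}$ is the image of $K$ in $\R^{2n}/Q$, where $Q$ is a Lagrangian subspace. Let $\sigma(K)$ be the infimum of the asymmetries of all Lagrangian shadows of $K$. Our main result is as follows.

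\begin{theorem}\label{main}
For every convex body $K\subset\R^{2n}$,
\[ \cG(K)\le\ehz(K)\le 5\,\bigl(1+\sigma(K)\bigr)^2\,\cG(K). \]
\end{theorem}

The theorem asks for a single $n$-dimensional shadow that is not too asymmetric. The fibers over this shadow may be as asymmetric as one likes, and may vary from point to point.

Call $K$ \emph{reversible} if it is preserved by an affine anti-symplectic involution. The basic examples are the compact sublevel sets of convex Hamiltonians with $H(q,-p)=H(q,p)$. Write $\overline K=\{(q,-p):(q,p)\in K\}$.

\begin{corollary}\label{reversible}
If a convex body $K\subset\R^{2n}$ has a centrally symmetric Lagrangian shadow, then $\ehz(K)\le20\,\cG(K)$. This applies to every reversible body, and also to every centrally symmetric one. Moreover, for an arbitrary convex body $K$,
\[ \cG(K\times\overline K)\ge \tfrac1{20}\,\ehz(K). \]
\end{corollary}

A nearly symmetric shadow may exist purely for reasons of volume. This gives a dimension-free bound in which no symmetry is assumed.

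\begin{theorem}\label{volume}
Let $K\subset\R^{2n}$ be a convex body contained in a Euclidean ball $B$, and suppose that $\vol(K)\ge v^{-2n}\vol(B)$. Then $\sigma(K)\le96v^2$, and therefore
\[ \ehz(K)\le 5\cdot10^4\,v^4\,\cG(K). \]
\end{theorem}

\begin{remark}
Theorem \ref{volume} cannot be proved by passing to a centrally symmetric convex subset. Let $K$ be the part of the unit ball that lies in the positive orthant, so that $v=2$. In action-angle coordinates the interior of $K$ is the product of a simplex and a cube, and $\cG(K)=\pi/4$ (see \cite{Traynor}). On the other hand, a subset of $K$ with center of symmetry $(q,p)$ projects into a rectangle of area $4q_jp_j$ in the $j$-th coordinate plane, and the smallest of these areas is at most $2/n$. The theorem applies equally to every orthogonal image of this body.
\end{remark}

For arbitrary convex bodies we lower the factor $4n^2$ to one that is linear in $n$.

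\begin{theorem}\label{linear}
For every convex body $K\subset\R^{2n}$ one has $\cZ(K)\le5n\,\cG(K)$.
\end{theorem}

\begin{remark}
We do not prove Conjecture \ref{conj} in full. In general we only know that $\sigma(K)\le n$, and we do not compare $\cZ$ with $\ehz$ beyond Theorem \ref{linear}. By Corollary \ref{reversible}, a universal bound $\ehz\le C\cG$ on all convex bodies is equivalent to a universal bound $\cG(K\times\overline K)\le C'\cG(K)$.
\end{remark}

Let us outline the proof of Theorem \ref{main}. Regard $K$ as fibered over the given shadow, and let $F$ be the central fiber. The formula of \cite{HK} amounts to an isoperimetric inequality for closed polygons. We use it to solve a Hamilton--Jacobi inequality, and so obtain a Lagrangian graph inside $K$ over a multiple of $F^\circ\cap(-F^\circ)$. Shearing along this graph places a rescaled copy of $F\times(F^\circ\cap(-F^\circ))$ in $K$. We then show that this product contains a large ball, however asymmetric $F$ may be.

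The last step follows the holomorphic method of \cite{OpenAI}. In place of the single symmetric planar domain used there, which goes back to Gross \cite{Gross}, we use a family of asymmetric ones, one for each chord of $F$ through the origin. The Lagrangian graph comes from Ma\~n\'e's action potential, as in weak KAM theory \cite{CIPP}. The proof of Theorem \ref{volume} adapts Szarek's volume ratio argument \cite{Szarek} to the Lagrangian Grassmannian.

Section \ref{prelim} collects the two tools that we take from earlier work. Section \ref{products} treats Lagrangian products, and Section \ref{graphs} contains the proofs of Theorem \ref{main} and Corollary \ref{reversible}. Theorems \ref{volume} and \ref{linear} are proved in Section \ref{nosymmetry}.

\section{Preliminaries}\label{prelim}

We work in $\R^{2n}=\R^n_q\times\R^n_p$ with $\omega=\sum dq_j\wedge dp_j$ and the standard complex structure $J$. A convex body is a compact convex set with non-empty interior. Its support function is $h_K(y)=\max_{x\in K}\ip xy$, and its polar is $K^\circ=\{h_K\le1\}$. The capacity of a ball of radius $r$ is $\pi r^2$. For Lagrangian products one has $\cG(aF\times bT)=ab\,\cG(F\times T)$ for all $a,b>0$.

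\subsection{An isoperimetric inequality}

Clarke's dual action principle \cite{Clarke} (see \cite[Section 2.3]{HK}) states that
\begin{equation}\label{clarke}
\ehz(K)=\frac12\min\int_0^1h_K^2(-J\dot z)\,dt ,
\end{equation}
where the minimum is over closed $W^{1,2}$ loops with $\int_0^1\ip{-J\dot z}{z}\,dt=1$. For facet normals of a polytope, the next lemma is one direction of the formula of \cite{HK}.

\begin{lemma}\label{iso}
Let $y_i=(v_i,\eta_i)\in\R^n\times\R^n$, $1\le i\le m$, be vectors with $\sum y_i=0$. Put $P_0=0$ and $P_i=v_1+\dots+v_i$. Then for every convex body $K$,
\[ \Bigl|\frac12\sum_{i=1}^m\ip{\eta_i}{P_{i-1}+P_i}\Bigr|\le\frac1{4\,\ehz(K)}\Bigl(\sum_{i=1}^mh_K(y_i)\Bigr)^2 . \]
\end{lemma}

\begin{proof}
Put $\ell=\sum h_K(y_i)$ and $A=\sum_{j<i}\omega(y_i,y_j)$. Expanding $\ip{\sum\eta_i}{\sum v_j}=0$ shows that the left-hand side equals $|A|/2$. Translating $K$ does not change $\ell$, so we may assume that $0\in\operatorname{int}K$, and also that no $y_i$ vanishes. Let $z$ be the loop with $-J\dot z=\ell y_i/h_K(y_i)$ on consecutive time intervals of lengths $h_K(y_i)/\ell$. Then $\int h_K^2(-J\dot z)=\ell^2$ and $\int\ip{-J\dot z}z=\pm A$. Reversing the order of the $y_i$ changes this sign. Hence \eqref{clarke} gives $|A|\,\ehz(K)\le\ell^2/2$.
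\end{proof}

\subsection{Balls from holomorphic maps}

For a real function $\psi$ on a domain in $\C^n$, write $\omega_\psi=\frac{i}{2\pi}\partial\bar\partial\psi$. Thus $\omega_{\pi|z|^2}=\sum dx_j\wedge dy_j$, where $z=x+iy$. The following is the holomorphic ball principle of \cite[Section 2]{OpenAI}, in our normalization; see also \cite{WN}. We recall the proof.

\begin{lemma}\label{ball}
Let $0\in U\subset\C^n$ be open and let $f:U\to\C^N$ be holomorphic. Assume that $f^{-1}(0)=\{0\}$, that $|f(z)|=O(|z|^k)$ near $0$, and that $\{|f|^2\le t\}$ is compact for each $t<1$. Let $\varepsilon>0$ and $\psi=\pi\varepsilon|z|^2+\frac2k|f|^2$. Then every ball of capacity $a<2$ embeds symplectically in $(\{|f|<1\},\omega_\psi)$.
\end{lemma}

\begin{proof}
Choose $a<\mu<2\beta<2$. Let $\chi$ be a smooth increasing convex function with $\chi(t)=e^t$ near $t=0$ and $\chi'(t)=\beta$ for $t\ll0$. The function $u=\frac2k\chi(\log|f|^2)$ is plurisubharmonic on $\{0<|f|<1\}$ and equals $\frac2k|f|^2$ outside a compact subset of $\{|f|<1\}$. Near the origin, $u\le2\beta\log|z|^2+O(1)$.

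Fix a closed ball $\{|z|\le r_2\}\subset\{|f|<1\}$. For $0<\delta\le1$ put $m_\delta=\mu\log(|z|^2+\delta)-M$, where $M$ is so large that $m_\delta<u-2$ on $\{|z|=r_2\}$ for all such $\delta$. Since $\mu<2\beta$, there is $r_1<r_2$, independent of $\delta$, with $m_\delta>u+2$ for $0<|z|\le r_1$. Replace $u$ on $\{|z|\le r_2\}$ by a regularized maximum of $u$ and $m_\delta$. This gives a smooth plurisubharmonic function $\tilde u$ that equals $m_\delta$ for $|z|\le r_1$ and equals $\frac2k|f|^2$ outside a compact set.

Put $\tilde\psi=\pi\varepsilon|z|^2+\tilde u$. The forms $(1-t)\omega_\psi+t\omega_{\tilde\psi}$, $0\le t\le1$, are K\"ahler, and $\tilde\psi-\psi$ has compact support. By Moser's argument, $\omega_\psi$ and $\omega_{\tilde\psi}$ are symplectomorphic. On $\{|z|<r_1\}$ we have $\tilde\psi=\Psi(|z|^2)$ for a function $\Psi$. The map $z\mapsto\sqrt{\Psi'(|z|^2)/\pi}\,z$ identifies this set symplectically with the ball of capacity $r_1^2\Psi'(r_1^2)\ge\mu r_1^2/(r_1^2+\delta)$, which exceeds $a$ for small $\delta$.
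\end{proof}

\section{Lagrangian products with an asymmetric factor}\label{products}

In this section we prove the following.

\begin{proposition}\label{product}
If $F\subset\R^n$ is a convex body with $0\in\operatorname{int}F$, then
\[ \cG\bigl(F\times(F^\circ\cap(-F^\circ))\bigr)\ge2 . \]
\end{proposition}

The embedding will be built from planar pieces, one for each of finitely many chords of $F$ through the origin. If the origin divides a chord in the ratio $\tau:(1-\tau)$, the corresponding piece must divide its area in the same ratio. The next lemma provides such a piece. Its case $\tau=\frac12$ appears in \cite[Section 3]{OpenAI}.

\begin{lemma}\label{lens}
Let $0<\tau<1$. There are a bounded convex domain $0\in L\subset\{\zeta\in\C:|\re\zeta|<1\}$ and a conformal map $g$ of $L$ onto the unit disc, with $g(0)=0$, having the following property. For every $\varepsilon>0$ and every sufficiently large integer $k$, there is a smooth function $I$ of $\zeta=x+iy\in L$ such that
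\begin{gather}
\partial_yI=\rho_k:=\frac{2k}{\pi}|g|^{2k-2}|g'|^2,\notag\\
-(1+\varepsilon)(1-\tau)|g|^{2k}-\varepsilon\le I\le(1+\varepsilon)\tau|g|^{2k}+\varepsilon.\label{Ibound}
\end{gather}
\end{lemma}

\begin{proof}
We first construct $L$. Put $\alpha=\pi\tau$ and $\kappa=2/(\pi^2\tau(1-\tau))$. On the strip of points $\xi=a+ib$ with $\frac{\alpha-\pi}2<a<\frac\alpha2$, consider $w=\sin\xi/\sin(\alpha-\xi)$. This is a M\"obius function of $e^{2i\xi}$, and
\begin{equation}\label{modulus}
1-|w|^2=\frac{\sin\alpha\,\sin(\alpha-2a)}{\sin^2(\alpha-a)+\sinh^2b}.
\end{equation}
Hence $w$ maps the strip conformally onto the unit disc. Let $\xi(w)$ be the inverse map, so that $\xi(0)=0$. Define $\Lambda$ on the disc by
\[ iw\Lambda'(w)=\kappa\,\xi(w),\qquad\Lambda(0)=0 . \]
The strip is star-shaped about $0$, so $\re(w\xi'/\xi)>0$ on the disc. By Alexander's theorem, $\Lambda$ is univalent and its image $L$ is convex (see \cite[Section 2.5]{Duren} for both facts). Put $g=\Lambda^{-1}$.

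The only singularities of $\xi$ on the unit circle are two logarithmic ones. So $\Lambda$ is continuous on the closed disc, and $L$ is bounded. The derivative $\frac d{dt}\re\Lambda(e^{it})=\kappa\re\xi(e^{it})$ equals $\frac1{\pi(1-\tau)}$ on one arc and $-\frac1{\pi\tau}$ on the complementary arc. By periodicity these arcs have lengths $2\pi(1-\tau)$ and $2\pi\tau$. Thus $\re\Lambda(e^{it})$ rises linearly by $2$ and then falls linearly by $2$. Its mean is $\re\Lambda(0)=0$, so its range is $[-1,1]$. Therefore $|\re\zeta|<1$ on $L$.

We now regard $w=g(\zeta)$ and $\xi=a+ib$ as functions on $L$, and put $N=\re(\bar\xi\,w\xi'(w))$. From $\partial_yw=-w/(\kappa\xi)$ we get
\[ \partial_ya=-\frac1\kappa\re\frac{w\xi'}{\xi}<0,\qquad
\partial_y|w|^{2k}=-\frac{2k\,a\,|w|^{2k}}{\kappa|\xi|^2},\qquad
\rho_k=\frac{2k|w|^{2k}}{\pi\kappa^2|\xi|^2}. \]
This gives two expressions for the density, valid where the denominators do not vanish:
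\begin{equation}\label{density}
\rho_k=-\frac{1}{\pi\kappa a}\,\partial_y|w|^{2k}=-\frac{2k|w|^{2k}}{\pi\kappa N}\,\partial_ya .
\end{equation}
On each vertical chord of $L$, the function $|w|$ tends to $1$ at both ends, and $a=0$ at its minimum. Since $\partial_ya<0$, the set $\{a=0\}$ is the graph of a smooth function $y_0(x)$. Define
\[ I(x+iy)=\int_{y_0(x)}^y\rho_k(x+it)\,dt . \]
Along a vertical chord, $|w|$ increases as one moves away from this graph.

Let $a_-=\frac{\alpha-\pi}{2(1+\varepsilon)}$ and $a_+=\frac{\alpha}{2(1+\varepsilon)}$. Suppose that $y>y_0(x)$, so that $a<0$ along the path of integration. Where $a\le a_-$ we have $1/(\pi\kappa|a|)\le(1+\varepsilon)\tau$. By the first expression in \eqref{density}, this part of the path contributes at most $(1+\varepsilon)\tau|g(\zeta)|^{2k}$ to $I$. In the same way, if $y<y_0(x)$, the part where $a\ge a_+$ contributes at most $(1+\varepsilon)(1-\tau)|g(\zeta)|^{2k}$ to $-I$. Since $a$ is monotone and varies by less than $\pi/2$, the second expression shows that the rest of the path contributes at most $M_k/\kappa$ to $|I|$, where
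\[ M_k=\sup_{a_-\le a\le a_+}\frac{k|w|^{2k}}{N}. \]
It remains to prove that $M_k\to0$.

We have $w\xi'=\sin\xi\,\sin(\alpha-\xi)/\sin\alpha$, and so
\[ 2N\sin\alpha=b\sinh2b\,\sin(\alpha-2a)+a\bigl(\cosh2b\,\cos(\alpha-2a)-\cos\alpha\bigr). \]
For $a_-\le a\le a_+$, the factor $\sin(\alpha-2a)$ is bounded below by a positive constant. Together with \eqref{modulus}, this shows that $(1-|w|^2)N\to\infty$ as $|b|\to\infty$, uniformly in $a$. Since $k|w|^{2k}(1-|w|^2)\le1$, the quotient $k|w|^{2k}/N$ is as small as we wish on $\{|b|\ge b_0\}$, for all $k$ at once, if $b_0$ is large. On the remaining compact part of the strip, $|w|\le r_0<1$, and $N/|w|^2=|\xi/w|^2\re(w\xi'/\xi)$ is continuous and positive. There the quotient is $O(kr_0^{2k-2})$. Hence $M_k\to0$, and \eqref{Ibound} follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{product}]
Fix $\gamma>0$. Choose points $v_1,\dots,v_m\in\partial F$ such that $F\subset(1+\gamma)\conv\{\pm v_j\}$. Then
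\begin{equation}\label{strips}
\{x:|\ip{v_j}x|\le1\text{ for all }j\}\subset(1+\gamma)\bigl(F^\circ\cap(-F^\circ)\bigr).
\end{equation}
The line $\R v_j$ meets $F$ in a segment $[-(1-\tau_j)b_j,\tau_jb_j]$, where $v_j=\tau_jb_j$ and $0<\tau_j<1$. Let $L_j$ and $g_j$ be given by Lemma \ref{lens} for $\tau_j$. Extend $\ip{b_j}\cdot$ complex linearly to $\C^n$, and put
\[ U=\{z\in\C^n:\ip{b_j}z\in L_j\text{ for all }j\}. \]
The $b_j$ span $\R^n$, so $U$ is a bounded open set.

Given $\varepsilon>0$, take $k$ so large that the functions $I_j$ of Lemma \ref{lens} exist for all $j$. The map $f:U\to\C^m$ with components $f_j(z)=g_j(\ip{b_j}z)^k$ satisfies the hypotheses of Lemma \ref{ball}. The symplectic form appearing there is
\[ \omega_\psi=\varepsilon\sum_{l=1}^ndx_l\wedge dy_l+\sum_{j=1}^m\rho_{k,j}(\ip{b_j}z)\;d\ip{b_j}x\wedge d\ip{b_j}y , \]
where $\rho_{k,j}=\partial_yI_j$. Define $\Phi:\{|f|<1\}\to\R^n_q\times\R^n_p$ by
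\[ \Phi(z)=(q(z),-x),\qquad q(z)=\varepsilon y+\sum_{j=1}^mI_j(\ip{b_j}z)\,b_j . \]
Then $\Phi^*\omega=\sum dx_l\wedge dq_l=\omega_\psi$. Each $I_j$ is non-decreasing along the vertical chords of $L_j$, so
\[ \ip{q(x+iy)-q(x+iy')}{y-y'}\ge\varepsilon|y-y'|^2 . \]
Hence $\Phi$ is injective, and it is a symplectic embedding.

We now locate its image. For $z\in U$ we have $|\ip{v_j}x|\le|\ip{b_j}x|<1$, so $-x$ lies in the set \eqref{strips}. By \eqref{Ibound},
\[ I_j(\ip{b_j}z)\,b_j\in(1+\varepsilon)|f_j(z)|^2F+\varepsilon[-b_j,b_j]. \]
Since $\sum|f_j|^2<1$, and $F$ is convex and contains $0$, the point $q(z)$ is within distance $\varepsilon R$ of $(1+\varepsilon)F$. Here $R=\sup_U|y|+\sum|b_j|$ does not depend on $\varepsilon$ or $k$. For small $\varepsilon$ we get $q(z)\in(1+\gamma)F$. By Lemma \ref{ball}, the product in the statement has Gromov width at least $2(1+\gamma)^{-2}$. Let $\gamma\to0$.
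\end{proof}

\section{Lagrangian graphs in convex bodies}\label{graphs}

Let $K\subset\R^n_q\times\R^n_p$ be a convex body with $0\in\operatorname{int}K$. Let $T$ be its projection to $\R^n_p$, and assume that $-T\subset\sigma T$. Put
\[ F=\{q:(q,0)\in K\},\qquad c=\ehz(K),\qquad r=\frac{2c}{5(1+\sigma)^2}, \]
and let $D=r\bigl(F^\circ\cap(-F^\circ)\bigr)\subset\R^n_p$. The following proposition is the only place where the EHZ capacity and the shadow are used.

\begin{proposition}\label{section}
For every $0<\lambda<1$ there is a smooth function $S$ on a neighborhood of $\lambda D$ such that $(\nabla S(p),p)\in K$ for all $p\in\lambda D$.
\end{proposition}

The required inclusion is equivalent to the inequalities $\ip{\nabla S(p)}v+\ip\eta p\le h_K(v,\eta)$ for all $v$ and $\eta$. Integrating them along paths suggests defining $S$ as an infimum over paths. The difficulty is to show that this infimum is finite. We do so by cutting a path into short pieces, closing each piece up, and applying Lemma \ref{iso}.

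\begin{proof}
A \emph{chain} consists of points $p_0,\dots,p_m\in D$ and vectors $\eta_1,\dots,\eta_m\in\R^n$, where $m\ge0$. Its steps are the vectors $y_i=(p_i-p_{i-1},\eta_i)$. Its \emph{length} and \emph{gain} are
\[ \ell=\sum_{i=1}^mh_K(y_i),\qquad G=\frac12\sum_{i=1}^m\ip{\eta_i}{p_{i-1}+p_i}. \]
Replacing a step $y_i$ by the two steps $ty_i$ and $(1-t)y_i$, where $0<t<1$, gives a chain with the same length and gain. We claim that $G-\ell$ is bounded above over all chains.

By the Hahn--Banach theorem, $h_F(v)=\min_\eta h_K(v,\eta)$. So for each $p\in D$ we may fix vectors $\eta^+(p)$ and $\eta^-(p)$ with
\[ h_K(p,\eta^+(p))\le r,\qquad h_K(-p,\eta^-(p))\le r . \]
These vectors are bounded uniformly in $p$, because $0\in\operatorname{int}K$. Hence the modified gain
\[ \widetilde G=G+\tfrac12\ip{\eta^+(p_0)}{p_0}+\tfrac12\ip{\eta^-(p_m)}{p_m} \]
differs from $G$ by a uniformly bounded amount.

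Consider the vectors
\[ (p_0,\eta^+(p_0)),\quad y_1,\ \dots,\ y_m,\quad(-p_m,\eta^-(p_m)). \]
Their sum has the form $(0,\eta)$, and $h_T(\eta)=h_K(0,\eta)\le\ell+2r$ by subadditivity. The assumption on $T$ gives
\[ h_K(0,-\eta)=h_T(-\eta)\le\sigma\,h_T(\eta)\le\sigma(\ell+2r). \]
Append $(0,-\eta)$ to the list and apply Lemma \ref{iso}. The partial sums of the first components are $0,p_0,\dots,p_m,0,0$, so we obtain
\begin{equation}\label{short}
|\widetilde G|\le\frac{(1+\sigma)^2(\ell+2r)^2}{4c}=\frac{(\ell+2r)^2}{10r}.
\end{equation}
We use two cases of this bound. A chain of length at most $2r$ has $|\widetilde G|\le8r/5$. The chain consisting of a single point $p$ has modified gain $e(p)=\frac12\ip{\eta^+(p)+\eta^-(p)}p$, and $|e(p)|\le2r/5$.

If a chain is cut in two at a point $p$, then $\widetilde G=\widetilde G_1+\widetilde G_2-e(p)$. After subdividing steps, any chain can be cut into at most $\ell/(2r)+1$ pieces, each of length at most $2r$. Therefore
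\[ \widetilde G\le\Bigl(\frac\ell{2r}+1\Bigr)\Bigl(\frac{8r}5+\frac{2r}5\Bigr)=\ell+2r , \]
which proves the claim.

For $p\in D$, let $S_0(p)$ be the infimum of $\ell-G$ over all chains that end at $p$. By the claim, $S_0$ is finite. Adding one step to a chain shows that for all $p,p'\in D$ and $\eta\in\R^n$,
\begin{equation}\label{step}
S_0(p')-S_0(p)\le h_K(p'-p,\eta)-\tfrac12\ip\eta{p+p'} .
\end{equation}
Taking $\eta=0$, we see that $S_0$ is Lipschitz. Let $p\in\operatorname{int}D$ be a point where it is differentiable. Apply \eqref{step} with $p'=p+tv$ and with $t\eta$ in place of $\eta$, divide by $t$, and let $t\downarrow0$. This gives
\[ \ip{\nabla S_0(p)}v+\ip\eta p\le h_K(v,\eta)\qquad\text{for all }v,\eta . \]
Thus $(\nabla S_0(p),p)\in K$ for almost every $p\in D$.

Finally, let $S$ be the convolution of $S_0$ with an even mollifier of small support. For $p\in\lambda D$, the point $(\nabla S(p),p)$ is an average of the points $(\nabla S_0(p-y),p-y)$. It lies in $K$ by convexity.
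\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the shadow of $K$ along a Lagrangian subspace $Q$ has asymmetry $\sigma$. After a linear symplectic change of coordinates, $Q=\R^n_q\times\{0\}$. A point that realizes the asymmetry is interior to the shadow, so it is the image of an interior point of $K$. Translating this point to the origin, we are in the setting of Proposition \ref{section}. With $S$ as given there, the map
\[ (q,p)\longmapsto\bigl(q+\tfrac12\nabla S(2p),\,p\bigr)=\tfrac12(2q,0)+\tfrac12\bigl(\nabla S(2p),2p\bigr) \]
is a symplectic embedding. By convexity it sends $\frac12F\times\frac\lambda2D$ into $K$. Proposition \ref{product} now gives
\[ \cG(K)\ge\frac12\cdot\frac{\lambda r}2\cdot2=\frac{\lambda\,\ehz(K)}{5(1+\sigma)^2}. \]
Let $\lambda\to1$, and take the infimum over $Q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{reversible}]
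The first statement is the case $\sigma(K)=1$ of Theorem \ref{main}. Every shadow of a centrally symmetric body is centrally symmetric. If $K$ is reversible, translate it so that the involution is linear. The fixed space $Q$ of the involution is Lagrangian, and the involution acts as $-1$ on $\R^{2n}/Q$. So the shadow along $Q$ is centrally symmetric.

For an arbitrary $K$, the product $K\times\overline K$ is preserved by the anti-symplectic involution $(q,p,q',p')\mapsto(q',-p',q,-p)$. The EHZ capacity of a symplectic Cartesian product of convex bodies is the minimum of the capacities of the factors (see \cite{HKOp}), and $\ehz(\overline K)=\ehz(K)$. The last statement follows.
\end{proof}

\section{Bodies with no symmetry}\label{nosymmetry}

The idea behind Theorem \ref{volume} is that $K$ has a centrally symmetric subset of comparable volume radius. This subset may be very thin in many directions, but its shadow along a suitable Lagrangian subspace is not.

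\begin{proof}[Proof of Theorem \ref{volume}]
We may assume that $B$ has radius $1$. Let $B_0$ be the unit ball centered at the origin. Following Stein \cite{Stein}, note that
\[ \int_K\vol\bigl(K\cap(2x-K)\bigr)\,dx=4^{-n}\vol(K)^2 . \]
So after a translation, the body $K_0=K\cap(-K)$ has volume at least $(2v)^{-2n}\vol(B_0)$. Since $K$ has diameter at most $2$, we have $K_0\subset B_0$ and $K\subset2B_0$. Put $h=h_{K_0}$, which is a $1$-Lipschitz function. All integrals over spheres below are with respect to the uniform probability measure. By the Blaschke--Santal\'o inequality,
\[ \int_{S^{2n-1}}h^{-2n}=\frac{\vol(K_0^\circ)}{\vol(B_0)}\le(2v)^{2n}. \]
The unitary group acts transitively on $S^{2n-1}$ and preserves the set of Lagrangian subspaces. Averaging over this group, we find a Lagrangian subspace $E$ whose unit sphere $S_E$ satisfies $\int_{S_E}h^{-2n}\le(2v)^{2n}$.

Let $t\le1$ be the minimum of $h$ on $S_E$, attained at $u_0$. Then $h\le2t$ on the cap $\{u\in S_E:|u-u_0|\le t\}$. This cap has measure at least $(t/3)^n$, because $S_E$ has a $t$-net with at most $(3/t)^n$ points. Hence
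\[ (t/3)^n(2t)^{-2n}\le(2v)^{2n},\qquad\text{that is,}\qquad t\ge\frac1{48v^2}. \]
The orthogonal projection of $K$ to $E$ therefore contains $t(B_0\cap E)$, and it is contained in $2(B_0\cap E)$. Its asymmetry is at most $2/t\le96v^2$. The kernel of the projection is the Lagrangian subspace $JE$, so $\sigma(K)\le96v^2$. Since $v\ge1$ and $5\cdot97^2<5\cdot10^4$, the rest follows from Theorem \ref{main}.
\end{proof}

For Theorem \ref{linear} we combine a symplectic version of John's position with Grothendieck's inequality. The latter states that for every real matrix $(a_{ij})$ and all unit vectors $X_i,Y_j$ in a Euclidean space, there are signs $s_i,t_j$ with
\[ \sum a_{ij}\ip{X_i}{Y_j}\le K_G\sum a_{ij}s_it_j , \]
where $K_G<1.79$ (see \cite{Krivine}).

\begin{proof}[Proof of Theorem \ref{linear}]
Among the affine symplectic images of balls that lie in $K$, choose one of maximal capacity; it exists by compactness. After an affine symplectic map and a dilation, it is the unit ball $B_0$. In particular $\cG(K)\ge\pi$. Let $M$ be the set of unit vectors $m$ with $h_K(m)=1$.

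Let $e\in\R^{2n}$, and let $A$ be a symmetric matrix with $AJ=-JA$, so that $\exp(tA)$ is symplectic. On the unit sphere, the support function of $te+\exp(tA)B_0$ is $1+t(\ip em+\ip{Am}m)+O(t^2)$. If $\ip em+\ip{Am}m<0$ on all of $M$, then for small $t>0$ this ellipsoid lies in the interior of $K$, which contradicts maximality. By the separation theorem, there are $m_i\in M$ and weights $\lambda_i>0$ with $\sum\lambda_i=1$ such that $\sum\lambda_im_i=0$, and such that the matrix $P=\sum\lambda_im_im_i^{T}$ is orthogonal to all such $A$. The last condition means that $P$ commutes with $J$. Since $\operatorname{tr}P=1$,
\[ \sum_{i,j}\lambda_i\lambda_j\ip{Jm_i}{m_j}^2=\operatorname{tr}(JPJ^TP)=\operatorname{tr}(P^2)\ge\frac1{2n}. \]
Apply Grothendieck's inequality with $a_{ij}=\lambda_i\lambda_j\ip{Jm_i}{m_j}$, $X_i=Jm_i$ and $Y_j=m_j$. We obtain vectors $u=\sum s_i\lambda_im_i$ and $u'=\sum t_j\lambda_jm_j$ with $|\omega(u,u')|\ge1/(2nK_G)$.

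Since $\pm u=\sum(1\pm s_i)\lambda_im_i$ is a non-negative combination of the $m_i$, we have $h_K(u)+h_K(-u)\le2$. The same holds for $u'$. After rescaling one of them, the linear functions $\ip u\cdot$ and $\ip{u'}\cdot$ form a conjugate pair in a linear symplectic coordinate system. In the plane of this pair, $K$ projects into a rectangle of area at most $4/|\omega(u,u')|$. Hence
\[ \cZ(K)\le8nK_G\le\frac{8K_G}{\pi}\,n\,\cG(K)\le5n\,\cG(K). \qedhere \]
\end{proof}

\end{document}
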